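\documentclass{article}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\rr}{\mathbf{R}}
\newcommand{\cc}{\mathbf{C}}
\newcommand{\zz}{\mathbf{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Ht}{H_{\mathrm{t}}}
\DeclareMathOperator{\tr}{tr}
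\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}

\title{Locality and heavy tails for the effective Hamiltonian\\ of reduced quantum Gibbs states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, above a threshold temperature, every marginal of a quantum Gibbs state is the Gibbs state of a quasi-local interaction. No commutativity is assumed, and the estimates are in operator norm and uniform in the region that is traced out. They also hold after local noise, and at any temperature for weak, ultraviolet regular couplings. For finite-range models, the effective interaction decays exponentially in the diameter of its terms.

In the classical case it also decays exponentially in the number of spins involved. We show that this is false for quantum spins in two or more dimensions, however high the temperature. In two dimensions the optimal decay in the number of spins is a stretched exponential with exponent~$1/2$. In particular, the cluster expansion of the effective Hamiltonian diverges.
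\end{abstract}

\section{Introduction}

A part of a system in thermal equilibrium is in general not described by the Gibbs state of its own Hamiltonian. If $H$ is the total Hamiltonian and $A$ is the region under observation, the marginal on $A$ is
\[
\rho_A=\frac{\tr_{A^c}\e^{-\beta H}}{\tr\e^{-\beta H}}=:\e^{-K_A}.
\]
Up to normalization, the effective Hamiltonian $K_A$ is known as the Hamiltonian of mean force in the theory of open systems~\cite{TMCA}, and as the entanglement or modular Hamiltonian in many-body theory. This paper is about the following question: if $H$ is local and the temperature is high, is $K_A$ local?

\medskip
For classical spins the answer has been known since the work of Griffiths and Pearce~\cite{GP} and of Israel~\cite{Is}. At high temperature, $K_A$ is a constant plus a sum of terms $\Phi_X$ supported in sets $X\subset A$, and
\begin{equation}\label{eq:strong}
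\sup_x\sum_{X\ni x}\e^{\kappa|X|+\mu\diam X}\|\Phi_X\|\le M
\end{equation}
with constants $\kappa,\mu,M>0$ that depend neither on $A$ nor on the volume. Some condition on the temperature is needed, because marginals of the low-temperature Ising model can fail to be Gibbsian~\cite{EFS}.

For quantum spins, Kuwahara, Kato and Brand\~ao~\cite{KKB} proposed a proof by cluster expansion. Its convergence estimate was later found to be flawed, which left the question open; see the discussions in~\cite{BCP,Ku}. Bluhm, Capel and P\'erez-Hern\'andez~\cite{BCP} proved a bound of the form~\eqref{eq:strong} when the terms of $H$ and their partial traces all commute. Kuwahara~\cite{Ku} obtained quasi-locality estimates without commutativity, but beyond one dimension they deteriorate with the size of the region traced out. Burke, Nakerst and Haque~\cite{BNH} gave perturbative and numerical evidence that $K_A/\beta$ differs from the Hamiltonian of $A$ only in a thin layer along the boundary.

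More is known about weaker properties. Decay of the conditional mutual information, which is one expectation value of a combination of four effective Hamiltonians, has been proved in several regimes~\cite{Ku,CR,BLMT,Ya}. The weak Gibbs property, which determines $K_A$ for cubes up to an error $o(|A|)$, holds at high temperature~\cite{JPT}, although not in general~\cite{Pe,We}. Neither property provides an effective interaction.

\medskip
We settle the question, and the answer is different for the two weights in~\eqref{eq:strong}. Let $H=H_0+\sum_Xv_X$, where $H_0$ is a sum of one-site terms, and let $d$ be any metric on the set of sites. Let $D_x$ be the change in $K_A$ caused by the couplings $v_X$ with $X\ni x$. Theorem~\ref{thm:main} gives the implication
\begin{equation}\label{eq:intro-main}
\begin{split}
&\sup_x\sum_{X\ni x}\e^{2|X|+\diam X}\int_0^\beta\|\e^{-sH_0}v_X\e^{sH_0}\|\dd s\le\frac1{100}\\
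&\hspace{30ex}\implies\quad\|D_x-D_x^{(r)}\|\le\e^{-r}
\end{split}
\end{equation}
for all $A$, $x$ and $r$. Here $D_x^{(r)}$ is the same quantity computed in the ball of radius $r$ around $x$. For finite-range models on $\zz^\nu$ at high temperature, this yields~\eqref{eq:strong} with $\kappa=0$ and with $\mu$ of order $\log(1/\beta)$. It also proves the boundary-layer picture of~\cite{BNH}, and the decay of the conditional mutual information in the operator form
\begin{equation}\label{eq:intro-cmi}
\|\log\rho_{ABC}+\log\rho_B-\log\rho_{AB}-\log\rho_{BC}\|\le\sum_{a\in A}\e^{-d(a,C)}
\end{equation}
for arbitrary disjoint sets $A,B,C$, which need not cover the system.

In the opposite direction, Theorem~\ref{thm:comb} exhibits a finite-range model on $\zz^2$ and a region $A$ such that, for every $\beta>0$ and every choice of the terms $\Phi_X$,
\begin{equation}\label{eq:intro-comb}
\sup_x\sum_{X\ni x}\e^{|X|^\theta}\|\Phi_X\|\ \text{ is bounded uniformly in the volume}\quad\implies\quad\theta\le\tfrac12 .
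\end{equation}
Hence~\eqref{eq:strong} fails for every $\kappa>0$, and the cluster expansion of $K_A$ cannot be absolutely convergent uniformly in the volume. The value $\theta=\frac12$ is attained at high temperature, by~\eqref{eq:intro-main}.

\medskip
Our starting point is an idea of Benoist, Panati and Raqu\'epas~\cite{BPR}. They showed that the energy exchanged through a perturbation $V$ is governed by the ultraviolet (UV) regularity of $V$, that is, by its smoothness under the unperturbed dynamics. Their exponential bound comes from continuing the Araki--Dyson cocycle $\e^{\ii s(H_0+V)}\e^{-\ii sH_0}$ to imaginary $s$. The continuation is bounded independently of the size of $H_0$, and real time then enters only through unitaries. The hypothesis in~\eqref{eq:intro-main} is a local version of their regularity condition.

We apply the same mechanism to a pair of Hamiltonians that are both unknown, namely $K_A$ and $K_A-D_x$. At $s=\pm\ii$ their cocycle is a ratio of two reduced Gibbs operators. No logarithm appears in this ratio, and we can localize it by the classical induction for polymer gases~\cite{GK,Do}. The operator $D_x$ is recovered from the two values at $\pm\ii$ by an integral over real times, of the kind used in quantum belief propagation~\cite{Ha}. Locality of $D_x$ thus follows from a Lieb--Robinson bound~\cite{LR} for $K_A$, which itself follows from locality of $D_x$. We close this loop in a seminorm for which neither step loses any decay.

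Heuristically, the same formula explains~\eqref{eq:intro-comb}. Times of order $t$ contribute with an exponentially small weight, and in such a time a local operator can spread over about $t^2$ sites of the plane. We do not determine the optimal exponent in dimension $\nu\ge3$, where our results place it between $1/\nu$ and $1/2$.

\paragraph{Structure.}
Section~\ref{sec:classical} recalls the classical argument and where it breaks down. In Section~\ref{sec:local} we prove~\eqref{eq:intro-main} and its consequences. The model behind~\eqref{eq:intro-comb} is presented in Section~\ref{sec:comb}, and the corresponding proofs are given in Section~\ref{sec:comb-proofs}. Appendix~\ref{app:TL} treats infinite systems.

\section{A brief look at the classical case}\label{sec:classical}

At high temperature, the Boltzmann factor of a classical spin system, averaged over the spins outside $A$, has the form
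\begin{equation}\label{eq:classical}
Z=\sum_{\{X_1,\dots,X_n\}\text{ disjoint}}w(X_1)\cdots w(X_n),
\end{equation}
where $w(X)$ is a small function of the spins in $X\cap A$. For each configuration in $A$, this is the partition function of a dilute polymer gas. The Koteck\'y--Preiss theorem~\cite{KP} expands $\log Z$ in clusters, with weights that are exponentially small in the total size of the cluster. Grouping the clusters by support gives~\eqref{eq:strong}.

\begin{example}\label{ex:ising}
For the Ising chain $H=-\sum_js_js_{j+1}$ and $A=\{0,r\}$, the marginal is $\frac14(1+s_0s_r\tanh^r\beta)$. The effective coupling is $\operatorname{artanh}(\tanh^r\beta)\sim\beta^r$ as $\beta\to0$. A general bound for nearest-neighbour models can therefore not be better than $(C\beta)^r$.
\end{example}

Formula~\eqref{eq:classical} remains true for quantum spins, with operator weights. Weights of overlapping polymers no longer commute, so the cluster expansion of the logarithm does not apply. What survives is the recursion for the \emph{ratios} of partition functions, provided the factors are kept in order.

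\section{Control of the range for regular couplings}\label{sec:local}

\subsection{Setup}

Let $\Lambda$ be a finite set with a metric $d$. Each site $x$ carries a full matrix algebra $\cA_x$ of any dimension, and $\cA_X:=\bigotimes_{x\in X}\cA_x$ is regarded as a subalgebra of $\cA_\Lambda$. We fix $\beta>0$ and self-adjoint operators $h_x\in\cA_x$ and $v_X\in\cA_X$ for $\emptyset\ne X\subset\Lambda$. After adding a constant to $h_x$, we may assume that $\sigma_x:=\e^{-\beta h_x}$ has trace one. For $\Gamma\subset\Lambda$, set
\[
H_0:=\sum_{x\in\Lambda}h_x,\qquad H_\Gamma:=H_0+\sum_{X\subset\Gamma}v_X .
\]
The full Hamiltonian is $H=H_\Lambda$. In $H_\Gamma$, the sites outside $\Gamma$ are decoupled.

\begin{definition}
Let $b\ge1$. A completely positive trace-preserving map $\cN_x$ on $\cA_x$ is a \emph{$b$-regular channel} if $\cN_x(\sigma_x)$ is invertible and the map
\[
\widetilde\cN_x:a\mapsto\cN_x(a\sigma_x)\,\cN_x(\sigma_x)^{-1}
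\]
has completely bounded norm at most $b$.
\end{definition}

The identity and the \emph{erasure} $a\mapsto\tr(a)\one/\tr(\one)$ are $1$-regular. They are all that is needed for marginals. If $h_x$ is a scalar, every unital channel is $1$-regular. Any channel for which $\cN_x(\sigma_x)$ is invertible is $b$-regular for some $b$. From now on, $b$ is fixed and $\cN=\bigotimes_x\cN_x$ denotes a product of $b$-regular channels.

\begin{definition}
The \emph{effective Hamiltonian} and its \emph{increments} are
\[
K^\cN_\Gamma:=-\log\cN(\e^{-\beta H_\Gamma}),\qquad
D^\cN_{\Gamma,x}:=K^\cN_\Gamma-K^\cN_{\Gamma\setminus\{x\}} .
\]
\end{definition}

If $\cN$ is the identity on $A$ and the erasure elsewhere, then $K_\Lambda^\cN$ equals $-\log\rho_A$ up to a constant. In general, $K_\emptyset^\cN=-\sum_x\log\cN_x(\sigma_x)$ is a sum of one-site terms. The decoupled sites factor out of $\cN(\e^{-\beta H_\Gamma})$. Hence
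\[
W_\Gamma^\cN:=K^\cN_\Gamma-K^\cN_\emptyset
\]
belongs to $\cA_\Gamma$, depends only on the terms and channels inside $\Gamma$, and acts trivially on erased sites. The same is true of $D^\cN_{\Gamma,x}=W^\cN_\Gamma-W^\cN_{\Gamma\setminus\{x\}}$.

The strength and the UV regularity of the couplings are measured by
\begin{equation}\label{eq:eps}
|v_X|_\beta:=\int_0^\beta\|\e^{-sH_0}v_X\e^{sH_0}\|\dd s,\qquad
\epsilon:=\max_x\sum_{X\ni x}(b\e^2)^{|X|}\e^{\diam X}|v_X|_\beta .
\end{equation}

\subsection{Results}

Throughout this subsection we assume $\epsilon\le1/100$.

\begin{theorem}\label{thm:main}
For all $\Gamma,Y\subset\Lambda$, all $x\in\Lambda$ and all $\cN$, the following hold.
\begin{enumerate}[label=(\roman*)]
\item $\|D^\cN_{\Gamma,x}\|\le3\epsilon$.
\item If $\Gamma'\setminus Y=\Gamma\setminus Y$ and $\cN'_y=\cN_y$ for all $y\notin Y$, then
\[
\|D^\cN_{\Gamma,x}-D^{\cN'}_{\Gamma',x}\|\le32\epsilon\,\e^{-d(x,Y)} .
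\]
\item For $O\in\cA_x$, $P\in\cA_Y$ and $t\in\rr$, with $K=K^\cN_\Gamma$,
\[
\|[O,\e^{\ii tK}P\e^{-\ii tK}]\|\le4\|O\|\|P\|\,\e^{|t|-d(x,Y)} .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The choice of $d$ and $H_0$ covers several situations.
\begin{enumerate}[label=(\alph*)]
\item Consider nearest-neighbour couplings of norm at most one on a graph of degree at most $z$, with $H_0$ scalar and $b=1$. Let $\beta<\beta_*:=(100\e^4z)^{-1}$ and let $d$ be $\log(\beta_*/\beta)$ times the graph distance. The decay at graph distance $r$ is then $(\beta/\beta_*)^r$, which has the optimal form by Example~\ref{ex:ising}.
\item The metric $d(x,y)=\alpha\log(1+|x-y|)$ covers couplings with power-law decay.
\item At any fixed temperature, the hypothesis holds for sufficiently weak couplings. The one-site Hamiltonians enter only through $|v_X|_\beta$, so a single site may be a large reservoir.
\end{enumerate}
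\end{remark}

We state three consequences. In the first two, $\rho_S$ denotes the marginal on $S$ of the Gibbs state of $H$.

\begin{corollary}\label{cor:skin}
For every $A\subset\Lambda$ there are $c\in\rr$ and self-adjoint $D_x\in\cA_A$ with $\|D_x\|\le3\epsilon$ such that
\[
-\log\rho_A=c+\beta\Big(\sum_{a\in A}h_a+\sum_{X\subset A}v_X\Big)+\sum_{x\notin A}D_x .
\]
For every $r>0$, $D_x$ is within $32\epsilon\,\e^{-r}$ of a self-adjoint operator supported in $\{a\in A:d(a,x)<r\}$.
\end{corollary}

In particular, $D_x$ is almost a scalar when $x$ is far from $A$. The correction to the Hamiltonian of $A$ is therefore concentrated at the boundary.

\begin{corollary}\label{cor:cmi}
For disjoint $A,B,C\subset\Lambda$,
\[
\|\log\rho_{ABC}+\log\rho_B-\log\rho_{AB}-\log\rho_{BC}\|\le64\epsilon\sum_{a\in A}\e^{-d(a,C)} .
\]
The same bound holds for the conditional mutual information $I(A:C|B)$.
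\end{corollary}

Decay of this operator is the hypothesis under which mixing times of Gibbs samplers for commuting Hamiltonians are estimated in~\cite{CGKR}.

For the last statement, a \emph{box} is a non-empty product of $\nu$ finite intervals of $\zz$.

\begin{corollary}\label{cor:boxes}
Let $\Lambda\subset\zz^\nu$ be a box and let $d(x,y)=\mu|x-y|_\infty$. There are self-adjoint $\Psi_Q\in\cA_Q$, indexed by boxes, such that
\[
K_\Lambda^\cN=K_\emptyset^\cN+\sum_{Q\subset\Lambda}\Psi_Q,\qquad
\|\Psi_Q\|\le32\epsilon\,(4r+4)^{\nu-1}\e^{-\mu r},
\]
where $r$ is the diameter of $Q$ for $|\cdot|_\infty$. The operator $\Psi_Q$ acts trivially on erased sites and depends only on the terms and channels inside $Q$. In particular, it does not depend on $\Lambda$.
\end{corollary}

\subsection{Proofs}

We first isolate the structure that the argument uses.

\begin{definition}
An \emph{operator gas of strength $\eta$} consists of positive definite $\varsigma_x\in\cA_x$ and of weights $w(X)\in\cA_X$, $X\neq\emptyset$, with two properties. First,
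\[
\max_x\sum_{X\ni x}\e^{|X|+\diam X}\|w(X)\|\le\eta .
\]
Second, for every $\Delta\subset\Lambda$ the operator
\[
\varrho_\Delta:=Z_\Delta\prod_{x\in\Lambda}\varsigma_x,\qquad Z_\Delta:=\sum_{\{X_1,\dots,X_n\}}w(X_1)\cdots w(X_n),
\]
is positive definite. The sum runs over the families of pairwise disjoint non-empty subsets of $\Delta$, and the empty family contributes $\one$.
\end{definition}

The next lemma is the usual high-temperature polymer representation (see for example~\cite{NR}), applied to the Araki--Dyson cocycle.

\begin{lemma}\label{lem:gas}
For each $\cN$ there is an operator gas of strength $2\epsilon$ with $\varsigma_x=\cN_x(\sigma_x)$ and $\varrho_\Delta=\cN(\e^{-\beta H_\Delta})$. The weight $w(X)$ depends on $\cN$ only through $(\cN_x)_{x\in X}$.
\end{lemma}

\begin{proof}
With $v_X(s):=\e^{-sH_0}v_X\e^{sH_0}\in\cA_X$, we have
\[
\e^{-\beta H_\Delta}\e^{\beta H_0}=\sum_{n\ge0}(-1)^n\sum_{X_1,\dots,X_n\subset\Delta}\ \int_{0<s_1<\dots<s_n<\beta}v_{X_1}(s_1)\cdots v_{X_n}(s_n)\dd s .
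\]
For a family $\cF$ of distinct sets, let $C(\cF)$ collect the terms with $\{X_1,\dots,X_n\}=\cF$. Replacing each operator by its norm gives
\[
\|C(\cF)\|\le\prod_{X\in\cF}(\e^{|v_X|_\beta}-1).
\]
Call two sets adjacent if they intersect. By inclusion--exclusion, $C(\cF)$ is the alternating sum of the cocycles of the subfamilies of $\cF$, and cocycles of families with disjoint unions multiply. Hence $C(\cF)$ factorizes over the connected components of $\cF$.

Let $u(X)$ be the sum of $C(\cF)$ over the connected families with union $X$, and put $w(X):=(\bigotimes_{x\in X}\widetilde\cN_x)(u(X))$. Multiplying the expansion on the right by $\e^{-\beta H_0}=\bigotimes_x\sigma_x$ and applying $\cN$ gives $\cN(\e^{-\beta H_\Delta})=\varrho_\Delta$. Moreover, $\|w(X)\|\le b^{|X|}\|u(X)\|$.

Cardinality and diameter are subadditive on connected families. It therefore suffices to bound the sum of $\prod_{X\in\cF}\zeta(X)$ over the connected $\cF$ whose union contains $x$, where
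\[
\zeta(X):=(\e^{|v_X|_\beta}-1)(b\e)^{|X|}\e^{\diam X}.
\]
Let $s_n$ be the maximum over $x$ of this sum, restricted to families with at most $n$ members. When a member $X\ni x$ is removed, the rest of the family splits into components with disjoint unions, each of which meets $X$. Thus $s_0=0$ and
\[
s_{n+1}\le\max_x\sum_{X\ni x}\zeta(X)(1+s_n)^{|X|}.
\]
Since $\e^t-1\le2t$ on $[0,1]$ and $1+2\epsilon\le\e$, induction gives $s_n\le2\epsilon$ for all $n$.
\end{proof}

For $P\in\cA_\Lambda$, define
\[
\osc_y(P):=\sup_{O\in\cA_y,\ \|O\|\le1}\|[O,P]\|,\qquad m_x(P):=\max_y\e^{-d(x,y)}\osc_y(P).
\]
Then $m_x(P^*)=m_x(P)$, and
\begin{equation}\label{eq:m}
\osc_y(P)\le m_y(P)\le\e^{d(x,y)}m_x(P),\qquad m_x(P)\le2\|P\|\e^{-d(x,Y)}\ \text{ if }P\in\cA_Y .
\end{equation}
Averaging $UPU^*$ over the unitaries $U\in\cA_y$ is a contraction that moves $P$ by at most $\osc_y(P)$. Doing so at each $y\in X$ produces an operator that commutes with $\cA_X$. Therefore
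\begin{equation}\label{eq:twirl}
\|[w,P]\|\le2\|w\|\sum_{y\in X}\osc_y(P)\qquad\text{for }w\in\cA_X .
\end{equation}

\begin{lemma}\label{lem:ratio}
Consider an operator gas of strength $\eta\le1/10$. For $x\in\Delta$, let $R_{\Delta,x}:=\varrho_\Delta\varrho_{\Delta\setminus\{x\}}^{-1}=Z_\Delta Z_{\Delta\setminus\{x\}}^{-1}$. Then, for all $P\in\cA_\Lambda$,
\[
\|R_{\Delta,x}-\one\|\le\eta,\qquad\|[R_{\Delta,x},P]\|\le\eta\,m_x(P).
\]
\end{lemma}

\begin{proof}
We use induction on $|\Delta|$. Sorting the families in $Z_\Delta$ according to the member that contains $x$, we get
\[
R_{\Delta,x}=\one+\sum_{x\in X\subset\Delta}w(X)\,T_X,\qquad T_X:=Z_{\Delta\setminus X}Z_{\Delta\setminus\{x\}}^{-1}.
\]
Write $X=\{x_1,\dots,x_k\}$ with $x_1=x$, and set $\Delta_j:=\Delta\setminus\{x_1,\dots,x_j\}$. Then
\[
T_X=R_{\Delta_{k-1},x_k}^{-1}\cdots R_{\Delta_1,x_2}^{-1},
\]
which is an empty product when $k=1$. Let $q:=10/9$. By the induction hypothesis and~\eqref{eq:m}, each factor satisfies
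\[
\|R^{-1}\|\le q,\qquad\|[R^{-1},P]\|\le q^2\|[R,P]\|\le\tfrac q9\,\e^{\diam X}m_x(P).
\]
Hence $\|w(X)T_X\|\le\e^k\|w(X)\|$. The Leibniz rule and~\eqref{eq:twirl} give
\[
\|[w(X)T_X,P]\|\le\big(2k+\tfrac{k-1}9\big)q^{k-1}\e^{\diam X}\|w(X)\|\,m_x(P).
\]
Since $k\le2^{k-1}$, the numerical factor is at most $\frac{19}9(2q)^{k-1}\le\e^k$. Summing over $X$ proves both bounds.
\end{proof}

It matters that $P$ is arbitrary in Lemma~\ref{lem:ratio}. This lets us apply the lemma to operators evolved by a dynamics that is not yet known to be local.

\begin{proposition}\label{prop:log}
Consider an operator gas of strength $\eta\le1/50$. Let $K:=-\log\varrho_\Lambda$, $\tau_t(P):=\e^{\ii tK}P\e^{-\ii tK}$ and $D_x:=K+\log\varrho_{\Lambda\setminus\{x\}}$. Then, for all $x$, all $P\in\cA_\Lambda$ and all $t\in\rr$,
\[
\|D_x\|\le\tfrac32\eta,\qquad\|[D_x,P]\|\le8\eta\,m_x(P),\qquad m_x(\tau_t(P))\le2\e^{|t|}m_x(P).
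\]
\end{proposition}

\begin{proof}
We first express $D_y$ through $R:=R_{\Lambda,y}$. Let $K':=K-D_y$ and $\cL(O):=KO-OK'$. The map $\cL$ is self-adjoint for the Hilbert--Schmidt product, and $\e^{z\cL}(O)=\e^{zK}O\e^{-zK'}$. Thus
\[
D_y=\cL(\one),\qquad G_y:=2\sinh(\cL)(\one)=(R^{-1})^*-R .
\]
Lemma~\ref{lem:ratio} gives
\begin{equation}\label{eq:G}
\|G_y\|\le3\eta,\qquad\|[G_y,P]\|\le3\eta\,m_y(P).
\end{equation}
We use the Fourier transform
\[
\frac{\omega}{2\sinh\omega}=\int_\rr k(s)\e^{\ii s\omega}\dd s,\qquad k(s):=\frac{\pi}{8\cosh^2(\pi s/2)},
\]
valid for $|\operatorname{Im}\omega|<\pi$. Taking $\omega=0$ and $\omega=\pm\ii$ shows that $\int k=\frac12$ and $\int k(s)\e^{|s|}\dd s\le1/\sin1<\frac65$. By the functional calculus for $\cL$,
\begin{equation}\label{eq:D}
D_y=\int_\rr k(s)\,\tau_s(G_y)\,c_y(s)\dd s,\qquad c_y(s):=\e^{\ii sK}\e^{-\ii sK'} .
\end{equation}
The cocycle $c_y(s)$ is unitary, so $\|D_y\|\le\frac32\eta$.

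Now fix $x$ and $P$, and set
\[
\varphi(t):=m_x(\tau_t(P)),\qquad\psi(t):=\max_y\e^{-d(x,y)}\|[D_y,\tau_t(P)]\| .
\]
Both functions are bounded, so $\bar\varphi:=\sup_t\e^{-|t|}\varphi(t)$ and $\bar\psi:=\sup_t\e^{-|t|}\psi(t)$ are finite.

\begin{description}
\item[Claim A] $\bar\psi\le4\eta\bar\varphi$.
\end{description}
Since $\partial_sc_y(s)=\ii\tau_s(D_y)c_y(s)$, differentiating $c_y(s)^*\tau_t(P)c_y(s)$ in $s$ gives
\[
\|[c_y(s),\tau_t(P)]\|\le\Big|\int_0^s\|[D_y,\tau_{t-u}(P)]\|\dd u\Big| .
\]
We commute~\eqref{eq:D} with $\tau_t(P)$, apply~\eqref{eq:G}, and multiply by $\e^{-d(x,y)}$. By~\eqref{eq:m},
\[
\psi(t)\le3\eta\int_\rr k(s)\Big(\varphi(t-s)+\Big|\int_0^s\psi(t-u)\dd u\Big|\Big)\dd s\le\tfrac{18}5\eta\,\e^{|t|}(\bar\varphi+\bar\psi).
\]
As $\frac{18}5\eta\le\frac1{10}$, Claim A follows.

\begin{description}
\item[Claim B] $\bar\varphi\le\varphi(0)+2\bar\psi+3\eta\bar\varphi$.
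\end{description}
The operator $\e^{-K'}=\varrho_{\Lambda\setminus\{y\}}$ is the tensor product of $\varsigma_y$ and an operator on the other sites. Hence, for $O\in\cA_y$ with $\|O\|\le1$, the operator $O_u:=\e^{\ii uK'}O\e^{-\ii uK'}$ stays in the unit ball of $\cA_y$. We have
\[
\partial_u\tau_{-u}(O_{u-t})=-\ii\tau_{-u}([D_y,O_{u-t}]).
\]
Integrating from $0$ to $t$, commuting with $P$ and using the Jacobi identity, we obtain
\begin{align*}
\|[O,\tau_t(P)]\|&\le\osc_y(P)+\Big|\int_0^t\|[[D_y,O_{u-t}],\tau_u(P)]\|\dd u\Big|\\
&\le\osc_y(P)+\Big|\int_0^t\Big(2\|[D_y,\tau_u(P)]\|+2\|D_y\|\osc_y(\tau_u(P))\Big)\dd u\Big| .
\end{align*}
Multiplying by $\e^{-d(x,y)}$ and maximizing over $O$ and $y$ gives $\varphi(t)\le\varphi(0)+|\int_0^t(2\psi+3\eta\varphi)|$. This proves Claim B.

\medskip
The two claims give $\bar\varphi\le\varphi(0)+11\eta\bar\varphi$. Hence $\bar\varphi\le2m_x(P)$ and $\|[D_x,P]\|\le\bar\psi\le8\eta\,m_x(P)$.
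\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
To the pair $(\Gamma,\cN)$ we associate the gas of Lemma~\ref{lem:gas}, with $w(X)$ replaced by $0$ whenever $X\not\subset\Gamma$. It has strength $\eta=2\epsilon\le1/50$, and $\varrho_\Delta=\cN(\e^{-\beta H_{\Delta\cap\Gamma}})$. Parts (i) and (iii) follow from Proposition~\ref{prop:log} and~\eqref{eq:m}.

For (ii), we turn the change of data into a commutator. For $S\subset\Lambda$, let $(\Gamma^S,\cN^S)$ be the pair that agrees with $(\Gamma',\cN')$ on $S$ and with $(\Gamma,\cN)$ elsewhere. Let $(\varsigma^S,w^S)$ be its gas. Add one qubit at each site, label the standard basis of these qubits by the subsets $S$, and set
\[
\hat\varsigma_y:=\sum_S\varsigma_y^S\otimes|S\rangle\langle S|,\qquad\hat w(X):=\sum_Sw^S(X)\otimes|S\rangle\langle S| .
\]
Here $\varsigma_y^S$ depends only on $S\cap\{y\}$ and $w^S(X)$ only on $S\cap X$. So this is an operator gas of strength $2\epsilon$ for the enlarged one-site algebras. Its increment at $x$ is
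\[
\hat D_x=\sum_SD^{\cN^S}_{\Gamma^S,x}\otimes|S\rangle\langle S| .
\]
Let $P$ flip all the added qubits in $Y$. The block $S=\emptyset$ of $\hat D_x-P\hat D_xP$ is $D^\cN_{\Gamma,x}-D^{\cN'}_{\Gamma',x}$. Its norm is at most $\|[\hat D_x,P]\|\le16\epsilon\,m_x(P)\le32\epsilon\,\e^{-d(x,Y)}$.
\end{proof}

In the next two proofs, $\cN[S]$ is the identity on $S$ and the erasure elsewhere.

\begin{proof}[Proof of Corollary~\ref{cor:skin}]
Take $\cN=\cN[A]$. Up to constants, $K^\cN_\Lambda=-\log\rho_A$ and $K^\cN_A=\beta(\sum_{a\in A}h_a+\sum_{X\subset A}v_X)$. Adding the sites of $A^c$ one at a time writes $K^\cN_\Lambda-K^\cN_A$ as a sum of increments $D_x:=D^\cN_{\Gamma_x,x}$. Apply Theorem~\ref{thm:main} with $Y=\{y:d(x,y)\ge r\}$, $\Gamma'=\Gamma_x\setminus Y$ and $\cN'=\cN$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cmi}]
Write $W^S:=W_\Lambda^{\cN[S]}$ and $D_a^S:=D_{\Lambda,a}^{\cN[S]}$. Constants and one-site terms cancel, so the operator to be estimated is
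\[
(W^{AB}-W^B)-(W^{ABC}-W^{BC}).
\]
Since $W_{\Lambda\setminus\{a\}}^\cN$ does not depend on $\cN_a$, we have $W^{S\cup\{a\}}-W^S=D_a^{S\cup\{a\}}-D_a^S$. Add the sites $a\in A$ one at a time in both brackets. Each site contributes two differences of the form $\pm(D_a^{S}-D_a^{S\cup C})$, and Theorem~\ref{thm:main}(ii) bounds each by $32\epsilon\,\e^{-d(a,C)}$. Finally, $I(A:C|B)$ is the expectation of this operator in the Gibbs state.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:boxes}]
For $Q=\prod_i[a_i,b_i]$, define
\[
\Psi_Q:=\sum_{p,q\in\{0,1\}^\nu}(-1)^{\sum_i(p_i+q_i)}\,W^\cN_{\prod_i[a_i+p_i,\,b_i-q_i]} .
\]
Since $W_\emptyset^\cN=0$, the sum over $Q\subset\Lambda$ telescopes to $W_\Lambda^\cN$. If $r=0$, then $\Psi_Q$ is a single increment and Theorem~\ref{thm:main}(i) applies. Otherwise, choose opposite faces $F,F'$ of $Q$ at distance $r$. Then $\Psi_Q$ is a signed sum of $4^{\nu-1}$ expressions
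\[
(W^\cN_\Gamma-W^\cN_{\Gamma\setminus F})-(W^\cN_{\Gamma\setminus F'}-W^\cN_{\Gamma\setminus(F\cup F')}).
\]
Remove the sites of $F$ one at a time in both brackets. By Theorem~\ref{thm:main}(ii) with $Y=F'$, each expression has norm at most $32\epsilon|F|\e^{-\mu r}$, and $|F|\le(r+1)^{\nu-1}$.
\end{proof}

\section{Heavy tails in a comb model}\label{sec:comb}

We now turn to decay in the number of spins. The model describes the growth of a tree. Tree growth was used by Bouch~\cite{Bo} to show that the complex-time dynamics of two-dimensional systems can become singular at a finite imaginary time. The obstruction found here is different, and is present for arbitrarily small $\beta$.

Each site $y\in\zz^2$ carries a qubit, with Pauli matrices $\mathsf X_y,\mathsf Z_y$ and occupation number $n_y=(\one-\mathsf Z_y)/2$. For integers $m,L\ge1$, the \emph{comb} consists of the \emph{spine} $p_j=(j,0)$, $1\le j\le m+2$, and of $m$ \emph{teeth} $\{(j,1),\dots,(j,L)\}$, $3\le j\le m+2$. With the edges along the spine and up each tooth, it is a tree rooted at $p_1$. For a vertex $y$, let
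\[
t_y:=n_{\text{parent of }y}\ \mathsf X_y\prod_{z\text{ child of }y}(\one-n_z),
\]
where the first factor is omitted for the root. We add one \emph{bath site} $o=(1,1)$. For $\lambda\in[-1,1]$, the Hamiltonian of the comb is
\begin{equation}\label{eq:comb}
\Ht+\lambda\,\mathsf Z_o(t_{p_1}+t_{p_2})+\lambda\sum_{j=3}^{m+2}t_{p_j},\qquad\Ht:=\sum_{y\text{ in a tooth}}t_y .
\end{equation}
Each term has norm at most one and acts on at most four sites, whose mutual distances are at most two.

\begin{definition}
The \emph{comb model} is obtained by placing in pairwise disjoint boxes of $\zz^2$ one translate of~\eqref{eq:comb} for each $m,L\ge1$ and each rational $\lambda\in[-1,1]$. For finite $\Lambda\subset\zz^2$, let $K_\Lambda$ be the effective Hamiltonian of the terms contained in $\Lambda$, with the erasure at the bath sites and the identity elsewhere.
\end{definition}

For $\theta>0$, set
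\[
\|K\|_\theta:=\inf\Big\{\max_x\sum_{X\ni x}\e^{|X|^\theta}\|\Phi_X\|\ :\ K=c\one+\sum_X\Phi_X,\ c\in\cc,\ \Phi_X\in\cA_X\Big\}.
\]

\begin{theorem}\label{thm:comb}
In the comb model, for every $\beta>0$ and every $\theta>\frac12$,
\[
\lim_{\Lambda\uparrow\zz^2}\|K_\Lambda\|_\theta=\infty .
\]
\end{theorem}

\begin{remark}
The exponent is sharp. A box of diameter $r$ in $\zz^2$ has at most $(r+1)^2$ sites. Apply Corollary~\ref{cor:boxes} with $\mu=2$ and scalar $H_0$. For any bounded finite-range interaction on $\zz^2$ and all small $\beta$, it bounds $\|K_\Lambda\|_{1/2}$ uniformly in the box $\Lambda$ and in the set of erased sites.
\end{remark}

Multiply each term of the Hamiltonian by its own variable and expand $K_\Lambda$ in a Taylor series in these variables. A non-empty multiset $\mathbf w$ of terms contributes an operator $\beta^{|\mathbf w|}K_{\mathbf w}$, supported in the union $X_{\mathbf w}$ of their supports. This series is the cluster expansion of $K_\Lambda$.

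\begin{corollary}\label{cor:diverge}
In the comb model, for every $\beta>0$,
\[
\sup_x\sum_{\mathbf w:\,X_{\mathbf w}\ni x}\beta^{|\mathbf w|}\|K_{\mathbf w}\|=\infty .
\]
\end{corollary}

\section{Proofs for the comb model}\label{sec:comb-proofs}

\subsection{Preliminaries on a single comb}

We use the following case of the two-constants theorem.

\begin{lemma}\label{lem:two}
Let $\phi$ be analytic in the disc $|z|<a$. If $|\phi|\le B$ on the disc and $|\phi|\le\delta$ on $(-a,a)$, then $|\phi(z)|\le\delta^{1/3}B^{2/3}$ for $|z|\le a/2$.
\end{lemma}

\begin{proof}
We may assume $\delta\le B$ and $a=1$. In either half-disc, the harmonic measure of the diameter seen from $z$ is $1-\frac2\pi|\arg\frac{1+z}{1-z}|$. For $|z|\le\frac12$ this is at least $1-\frac4\pi\arctan\frac12>\frac13$. The claim follows because $\log|\phi|$ is subharmonic.
\end{proof}

Fix $m$ and $L$. Let $\cK$ be the span of the configurations of the comb in which the parent of every occupied vertex other than the root is occupied. This space is invariant under each $t_y$. Sorting by the number of occupied spine sites,
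\[
\cK=\bigoplus_{j=0}^{m+2}\cK_j,\qquad\cK_0\cong\cK_1\cong\cK_2\cong\cc,\qquad\cK_{2+k}\cong(\cc^{L+1})^{\otimes k}.
\]
The basis vector $e_l\in\cc^{L+1}$, $0\le l\le L$, describes a tooth filled up to height $l$. We write $\Omega\in\cK_0$ for the empty configuration. For $\ell=(\ell_1,\dots,\ell_m)$ we write $e_\ell:=\bigotimes_ke_{\ell_k}\in\cK_{m+2}$ and $|\ell|:=\sum_k\ell_k$.

The operator $\Ht$ vanishes on $\cK_0\oplus\cK_1\oplus\cK_2$. On $\cK_{2+k}$ it equals $T_1+\dots+T_k$, where $T_i$ is the adjacency matrix $T$ of the path $\{0,\dots,L\}$ acting on the $i$th factor. Moreover, $t_{p_j}=a_j+a_j^*$ on $\cK$, where $a_j$ maps $\cK_{j-1}$ isometrically into $\cK_j$ and vanishes on the other summands. For $j\ge3$, $a_j\xi=\xi\otimes e_0$. Set
\[
S_\pm:=\pm(a_1+a_2)+\sum_{j\ge3}a_j,\qquad V_\pm:=S_\pm+S_\pm^* .
\]
After erasure of the bath site, the Gibbs operator of~\eqref{eq:comb} restricted to $\cK$ is
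\[
\varrho(\lambda):=\tfrac12\e^{-\beta(\Ht+\lambda V_+)}+\tfrac12\e^{-\beta(\Ht+\lambda V_-)} .
\]

The norm of $\Ht$ grows with $m$, but $V_\pm$ is UV regular uniformly in $m$. The Araki--Dyson bound, used as in~\cite{BPR}, therefore gives a disc of analyticity of fixed size.

\begin{lemma}\label{lem:analytic}
There is $\lambda_0\in(0,1]$, depending only on $\beta$, such that $F(\lambda):=\log\varrho(\lambda)-\log\varrho(0)$ extends analytically to $|\lambda|<\lambda_0$, with $\|F(\lambda)\|\le1$.
\end{lemma}

\begin{proof}
For $j\ge3$ and $\xi\in\cK_{j-1}$, we have $\e^{s\Ht}a_j\e^{-s\Ht}\xi=\xi\otimes\e^{sT}e_0$, and $\|T\|\le2$. Hence $\|\e^{s\Ht}V_\pm\e^{-s\Ht}\|\le2\e^\beta$ for $|s|\le\beta/2$. With $\varrho_0:=\varrho(0)$, the Dyson series gives
\[
\varrho(\lambda)=\varrho_0^{1/2}(\one+Y(\lambda))\varrho_0^{1/2},\qquad\|Y(\lambda)\|\le\exp(2\beta\e^\beta|\lambda|)-1 .
\]
Choose $\lambda_0$ so that $\|Y(\lambda)\|\le\frac12$ for $|\lambda|<\lambda_0$. With $B_u:=\varrho_0^{1/2}(u+\varrho_0)^{-1}$, the principal logarithm satisfies
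\begin{equation}\label{eq:F}
\begin{split}
F(\lambda)&=\int_0^\infty\big((u+\varrho_0)^{-1}-(u+\varrho(\lambda))^{-1}\big)\dd u\\
&=\int_0^\infty B_u\,Y(\lambda)\big(\one+\varrho_0(u+\varrho_0)^{-1}Y(\lambda)\big)^{-1}B_u\dd u .
\end{split}
\end{equation}
The operator between the two factors $B_u$ is analytic in $\lambda$ and has norm at most one. Since $\int_0^\infty B_u^2\dd u=\one$, the Cauchy--Schwarz inequality gives $\|F(\lambda)\|\le1$.
\end{proof}

We denote divided differences by square brackets. Let $f(x):=\e^{-\beta x}$ and
\[
g(x):=\frac{f[0,0,x]}{f[0,x]}=\frac1x-\frac{\beta}{1-\e^{-\beta x}} .
\]
The function $g$ is analytic and bounded on $\rr$, and has poles at the non-zero multiples of $2\pi\ii/\beta$. Define the continuous function
\[
\gamma(E_1,\dots,E_m):=g[0,\,E_1,\,E_1+E_2,\dots,\,E_1+\dots+E_m]
\]
on $[-2,2]^m$.

\begin{lemma}\label{lem:coefficient}
The coefficient of $\lambda^{m+2}$ in $\langle e_\ell,F(\lambda)\Omega\rangle$ is
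\[
-\beta\,\langle e_\ell,\gamma(T_1,\dots,T_m)\,e_0^{\otimes m}\rangle .
\]
\end{lemma}

\begin{proof}
By~\eqref{eq:F} and the Dyson series, this coefficient is built from products of $m+2$ factors $V_\pm$, separated by functions of $\Ht$. To lead from $\cK_0$ to $\cK_{m+2}$, every factor must raise the index. The coefficient is therefore unchanged if we replace $\varrho(\lambda)$ by
\[
\varrho^\uparrow(\lambda):=\tfrac12f(\Ht+\lambda S_+)+\tfrac12f(\Ht+\lambda S_-).
\]
Let $\cK':=\bigoplus_{j\ge2}\cK_j$, let $\xi:=a_2a_1\Omega$, and let $J$ be the restriction of $\Ht+\lambda S_\pm$ to $\cK'$, which does not depend on the sign. The blocks $\cK_0\to\cK_1$ and $\cK_1\to\cK'$ of $f(\Ht+\lambda S_\pm)$ are odd in the sign and cancel. On $\cK_0\oplus\cK_1\oplus\cK'$ we are left with
\[
\varrho^\uparrow(\lambda)=\begin{pmatrix}1&0&0\\0&1&0\\\lambda^2f[0,0,J]\xi&0&f(J)\end{pmatrix}
=f(N),\qquad N:=\begin{pmatrix}0&0&0\\0&0&0\\\lambda^2g(J)\xi&0&J\end{pmatrix}.
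\]
The second equality uses $f[0,J]g(J)=f[0,0,J]$. The matrix $N$ is block triangular with self-adjoint diagonal blocks with respect to $\bigoplus_j\cK_j$, so its spectrum is real. The principal logarithm of $\varrho^\uparrow(\lambda)$ is thus $-\beta N$.

Finally, the component of $(z-J)^{-1}\xi$ in $\cK_{m+2}$ is
\[
\lambda^m\prod_{k=0}^m(z-T_1-\dots-T_k)^{-1}e_0^{\otimes m}.
\]
By Cauchy's formula for divided differences, the corresponding component of $g(J)\xi$ is $\lambda^m\gamma(T_1,\dots,T_m)e_0^{\otimes m}$.
\end{proof}

\subsection{Proof of the heavy tails}

On the diagonal $E_1=\dots=E_m=E$, the function $\gamma$ has a pole at $E=2\pi\ii/(m\beta)$, which approaches the real axis as $m$ grows. We show that fast decay of the effective interaction would give polynomial approximations of $\gamma$ that are incompatible with this pole.

\begin{proof}[Proof of Theorem~\ref{thm:comb}]
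We may assume $\theta\le1$. Suppose that $\|K_\Lambda\|_\theta<M$ along a sequence of sets exhausting $\zz^2$. Below, $C$ denotes constants that depend only on $\beta$, $\theta$ and $M$.

\begin{description}
\item[Claim A] For all large $m$ there is a polynomial $p$ of degree at most $m^2$ such that
\[
|\gamma(E,\dots,E)-p(E)|\le\e^{-m^{2\theta}/4}\qquad\text{for }E\in[-2,2].
\]
\end{description}
Fix $m$, $L$ and a rational $\lambda$, and take $\Lambda$ in the sequence large enough to contain the box of the corresponding comb. Distinct boxes do not interact. So $K_\Lambda$ is the effective Hamiltonian of this comb plus an operator acting on other sites. Consider its matrix element between $\Omega$ and $e_\ell$, with all other sites empty. This element equals $-\langle e_\ell,F(\lambda)\Omega\rangle$. A term $\Phi_X$ contributes to it only if $X$ contains all the $m+2+|\ell|$ sites occupied in $e_\ell$. Therefore
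\[
|\langle e_\ell,F(\lambda)\Omega\rangle|\le M\e^{-|\ell|^\theta},
\]
and by continuity this holds for all $\lambda\in[-1,1]$. Lemmas~\ref{lem:two}, \ref{lem:analytic} and~\ref{lem:coefficient}, together with Cauchy's estimate on $|\lambda|=\lambda_0/2$, give
\begin{equation}\label{eq:coeff}
|\langle e_\ell,\gamma(T_1,\dots,T_m)e_0^{\otimes m}\rangle|\le C^m\e^{-|\ell|^\theta/3},
\end{equation}
uniformly in $L$.

We have $e_l=U_l(T/2)e_0$, where $U_l$ is the Chebyshev polynomial of the second kind. As $L\to\infty$, the spectral measure of $T$ for $e_0$ converges weakly to the semicircle law on $[-2,2]$. The functions $U_l(E/2)$ form an orthonormal basis for that law. Hence the coefficients of $\gamma$ in the basis $\prod_kU_{\ell_k}(E_k/2)$ obey the bound~\eqref{eq:coeff}. Since $|U_l(E/2)|\le l+1$ on $[-2,2]$, the expansion converges uniformly, and its sum is $\gamma$ by continuity. Keep the terms with $|\ell|\le m^2$ and restrict to the diagonal. The error is at most
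\[
C^m\sum_{n>m^2}(n+1)^{2m}\e^{-n^\theta/3}.
\]
For $n>m^2$ we have $m\log(n+1)\le\sqrt n\log(n+1)=o(n^\theta)$. This proves Claim A.

\begin{description}
\item[Claim B] For large $m$, no such polynomial exists.
\end{description}
Let $P(E):=m!\,E^mp(E)$ and
\[
\delta_m(E):=m!\,E^m\gamma(E,\dots,E)=\sum_{j=0}^m(-1)^{m-j}\binom mj g(jE).
\]
For large $m$, Claim A gives $|\delta_m-P|\le\e^{-m^{2\theta}/5}$ on $[-2,2]$. As $g$ is bounded on $\rr$, it follows that $|P|\le C^m$ there. Bernstein's inequality states that a polynomial of degree at most $n$ that is bounded by $1$ on $[-2,2]$ is bounded by $|w|^n$ at $E=w+w^{-1}$, for $|w|\ge1$. Since $|w|\le1+|E|$ and $\deg P\le m^2+m$,
\[
|P(E)|\le C^m\qquad\text{for complex $E$ with }|E|\le\frac{4\pi}{m\beta}.
\]

Let $\chi(u):=(1-\e^{-u})/u$. Both $\chi(u)$ and $\chi(u)g(u/\beta)=\beta(\chi(u)-1)/u$ are entire. Hence so is
\[
\phi(z):=(\delta_m-P)\Big(\frac z{m\beta}\Big)\prod_{j=1}^m\chi\Big(\frac{jz}m\Big).
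\]
For large $m$ we have $|\phi|\le C^m$ on the disc $|z|<4\pi$, and $|\phi|\le C^m\e^{-m^{2\theta}/5}$ on its real diameter. By Lemma~\ref{lem:two},
\[
|\phi(2\pi\ii)|\le C^m\e^{-m^{2\theta}/15}.
\]
On the other hand, $\chi(2\pi\ii)=0$, so only the term $j=m$ of $\delta_m$ contributes at $z=2\pi\ii$. Using $\prod_{j=1}^{m-1}|1-\e^{-2\pi\ii j/m}|=m$, we find
\[
|\phi(2\pi\ii)|=\frac\beta{2\pi}\prod_{j=1}^{m-1}\frac{|1-\e^{-2\pi\ii j/m}|}{2\pi j/m}\ge\frac{\beta m}{(2\pi)^m}.
\]
Since $2\theta>1$, the last two bounds are incompatible for large $m$. This proves Claim B, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:diverge}]
Suppose that the supremum is finite for some $\beta_0>0$. In each finite $\Lambda$ the series then converges for $|\beta|<\beta_0$. Since $K_\Lambda$ is real analytic in $\beta\in\rr$, the sum equals $K_\Lambda$ up to a constant. Now $|X_{\mathbf w}|\le4|\mathbf w|$. At $\beta=\e^{-4}\beta_0$, the quantity $\|K_\Lambda\|_1$ is therefore bounded uniformly in $\Lambda$. This contradicts Theorem~\ref{thm:comb} with $\theta=1$.
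\end{proof}

\appendix

\section{Marginals in infinite volume}\label{app:TL}

Let $h_x$ and $v_X$ be given on all of $\zz^\nu$. Assume that $\epsilon\le1/100$, where in~\eqref{eq:eps} we take $b=1$, $d(x,y)=\mu|x-y|_\infty$ with $\mu>0$, and the supremum over $x\in\zz^\nu$. Fix any $A\subset\zz^\nu$, and let $\cA_A$ be its quasi-local algebra. Erasing the complement of $A$, Corollary~\ref{cor:boxes} defines $\Psi_Q\in\cA_{Q\cap A}$ for every box $Q$.

\begin{proposition}
The terms $(\beta h_a)_{a\in A}$ and $(\Psi_Q)_Q$ generate a strongly continuous dynamics on $\cA_A$. Let $\omega$ be a weak-$*$ limit of the Gibbs states of the original model at inverse temperature $\beta$, along boxes increasing to $\zz^\nu$. Then the restriction of $\omega$ to $\cA_A$ is a KMS state for this dynamics at inverse temperature $1$.
\end{proposition}

\begin{proof}
By Corollary~\ref{cor:boxes},
\[
\sup_{x,y}\,(1+|x-y|_\infty)^{\nu+1}\sum_{Q\ni x,y}\|\Psi_Q\|<\infty .
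\]
Under this condition, and for arbitrary one-site terms, the finite-volume dynamics converge in norm on each observable, uniformly on compact time intervals~\cite[Section~3]{NSY}. The limit is strongly continuous because the one-site algebras are finite dimensional.

For a box $\Lambda$, the marginal on $A\cap\Lambda$ of the Gibbs state in $\Lambda$ is the Gibbs state of $\sum_{a\in A\cap\Lambda}\beta h_a+\sum_{Q\subset\Lambda}\Psi_Q$ at inverse temperature $1$. Extended by the tracial state on $A\setminus\Lambda$, it is a KMS state for the corresponding finite-volume dynamics. Weak-$*$ limits of KMS states of strongly convergent dynamics are KMS states of the limit~\cite[Proposition~5.3.25]{BR}.
\end{proof}

\end{document}
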